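\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}

\def\R{{\mathbb R}}
\def\HH{{\mathcal H}}
\def\T{{\mathcal T}}
\def\eps{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Cl}{Cl}
\renewcommand{\hat}{\widehat}
\renewcommand{\tilde}{\widetilde}

\begin{document}

\title{Topological classification of Lozi attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Lozi attractors with different parameters in the
Misiurewicz region are never homeomorphic. This is the analogue, for
Lozi maps, of the Ingram conjecture for tent maps. The same holds in
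the three-parameter family of Lozi-like maps of Misiurewicz and
\v{S}timac. No parameter is excluded, and homeomorphisms are not
assumed to respect the dynamics or to extend to the plane.
\end{abstract}

\section{Introduction}

The starting point of this paper is the work~\cite{MS1,MS2} of
Misiurewicz and \v{S}timac on the Lozi maps
$L_{a,b}(x,y)=(1+y-a|x|,bx)$. In~\cite{MS2} these maps are placed in
the family
\[
F_{a,b,c}(x,y)=(1+y-a|x|-cx,\ bx),
\]
whose parameters satisfy
\begin{enumerate}
\item[(A1)] $0<b<1$, $c\ge0$,
\item[(A2)] $(2a+b)\bigl(1-\frac{c^2}{(a+b)^2}\bigr)<4$,
\item[(A3)] $(a-c)\sqrt2>b+2$.
\end{enumerate}
Each such map has a strange attractor $\Lambda_{a,b,c}$, the closure of
the unstable manifold of a fixed point. For $c=0$ one gets the Lozi
maps with $b>0$, $2a+b<4$ and $a\sqrt2>b+2$. This triangle contains the
original parameter set of Misiurewicz~\cite{M}.

Computer experiments in~\cite{MS2} suggest that symbolic dynamics
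determines the parameters of a Lozi map, and that the third parameter
produces new dynamics. We show that the parameters can be recovered
even if the dynamics is forgotten.

\begin{theorem}\label{main}
Let $(a,b,c)$ and $(a',b',c')$ satisfy {\rm(A1)--(A3)}. If the continua
$\Lambda_{a,b,c}$ and $\Lambda_{a',b',c'}$ are homeomorphic, then
$(a,b,c)=(a',b',c')$.
\end{theorem}

The corresponding statement for inverse limits of tent maps is the
Ingram conjecture, proved by Barge, Bruin and \v{S}timac~\cite{BBS}.
Their proof uses a ray that winds onto the core of the inverse limit. A
Lozi attractor corresponds to the core alone, and the classification
results for cores, such as~\cite{ABC1}, make assumptions on the
critical orbit. In the uniformly hyperbolic setting, Barge and
Swanson~\cite{BSw} proved that homeomorphic one-dimensional
substitution tiling spaces carry substitutions with conjugate powers.
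For Lozi maps the closest results are due to Boro\'nski and \v{S}timac.
They represent the attractors as inverse limits of densely branching
trees~\cite{BS1}, and they characterize conjugacy by the set of
kneading sequences~\cite{BS2}. We do not use these results.

Our proof rests on a feature that tent maps lack. Nested folds of a
Lozi attractor have their tips at different places, and under iteration
these tips move apart. We deduce that every embedding of the attractor
in the plane respects the transverse order of unstable segments near
the fixed point. So a homeomorphism matches homoclinic orbits, and this
gives a conjugacy. The same tips convert stable distances into unstable
ones. This forces a conjugacy to preserve certain ratios of logarithms
of eigenvalues, in the spirit of the modulus of Palis~\cite{P}, and
those ratios determine the parameters.

Section~\ref{sec:def} fixes the notation and lists what we need
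from~\cite{MS2}. In Section~\ref{sec:cont} we show that subcontinua of
the attractor grow. In Section~\ref{sec:symb} we find folds whose tips
stay away from the $y$-axis, and in Section~\ref{sec:pairs} we use one
of them to study pairs of orbits. Embeddings are treated in
Section~\ref{sec:emb}, the conjugacy is built in
Section~\ref{sec:conj}, and the parameters are recovered in
Section~\ref{sec:par}. One computation is left to the Appendix.

\section{Definitions}\label{sec:def}

Fix parameters satisfying (A1)--(A3), and write $F$ and $\Lambda$ for
the map and its attractor. Let $\Gamma$ be the $y$-axis. On the closed
right and left half-planes $F$ equals
$F_\pm(x,y)=(1+y-(c\pm a)x,\,bx)$. An \emph{itinerary} of a point is a
sequence of signs recording closed half-planes that contain its
iterates. We use the following facts from~\cite[Sections 3 and 5 and
the Appendix]{MS2}.
\begin{enumerate}
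\item[(P1)] We have $b<1/2$. Put
$d=\frac12\bigl(a-c-\sqrt{(a-c)^2-4b}\bigr)$. Then $0<2d<a-c$ and
$\lambda:=b/d>\sqrt2$. The cones $K^u=\{|y|\le d|x|\}$ and
$K^s=\{b|x|\le d|y|\}$ meet only at $0$. The maps $DF_\pm$ preserve
$K^u$ and multiply $|x|$ there by at least $\lambda$. Their inverses
preserve $K^s$ and multiply $|y|$ there by at least $\lambda/b$.
\item[(P2)] There is a fixed point $X$ in the open first quadrant, with
eigenvalues $-\mu<-1$ and $\nu\in(0,1)$. Let $W$ be its unstable
manifold, and let $D$ be the point where its expanding eigenline meets
$\Gamma$. Then $F^2(D)$ is in the open left half-plane. The triangle
$\Theta$ with vertices $F(D),F^2(D),F^3(D)$ satisfies
$F(\Theta)\subset\Theta$ and $\Lambda=\bigcap_nF^n(\Theta)=\Cl W$. The
contracting eigenline of $X$ meets $\Theta$ in a segment $\sigma=[X,N]$
that lies in the open right half-plane, and $N$ is an interior point of
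the side $[F(D),F^3(D)]$.
\item[(P3)] Let $H_1$ be the triangle with vertices $X,F(D),N$. The set
$H=\bigcup_{n\ge0}F^n(H_1)$ is the union of finitely many of these
polygons, $\partial H\subset\sigma\cup W$, and
$\Lambda=\bigcap_nF^n(H)$.
\end{enumerate}

A vector, segment or line is called \emph{unstable} (\emph{stable}) if
its direction is in $K^u$ (in $K^s$). The letter $C$ denotes positive
constants, and $\asymp$ means equality up to a factor between $1/C$ and
$C$.

The set $W$ is an injectively immersed line with unstable edges. We
speak of its \emph{line topology}, and write $[P,Q]^u$ for its arcs.
Its \emph{corners} are its points on $\bigcup_{n\ge1}F^n(\Gamma)$. By
induction, the two edges leaving a corner both go to the left or both
go to the right. So $W$ crosses a stable line at a common point if and
only if that point is not a corner. Let $\HH$ be the set of points of
$W$ whose orbits avoid $\Gamma$ and enter $\sigma$. Put
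$\HH_\sigma=(\HH\cap\sigma)\smallsetminus\{X\}$.

Take affine coordinates $(u,s)$ in which $F_+(u,s)=(-\mu u,\nu s)$,
$u(D)<0$ and $s(N)>0$. Then $s\ge0$ on $\Theta$. Fix $\rho>0$ so small
that $u<-\rho$ on $\Theta\cap\Gamma$ and that
\[
R=\Theta\cap\{|u|\le\rho\}
\]
contains no vertex of $\Theta$. A continuum in $\Theta$ \emph{crosses}
$R$ if it meets both lines $u=\pm\rho$. Its image then crosses $R$ too.

A \emph{strand} is a segment of $W$ in $R$ that crosses $R$ and
contains no corner. Distinct strands are disjoint. The top and bottom
sides of $R$ are strands, denoted $A_X$ and $A_N$. If $A$ is a strand,
or the trapezoid between two strands, put $A^n=F_+^n(A)\cap R$. This is
a set of the same kind, and $A^n\subset F^n(A)$. If $P\in\HH$, then
$F^n(P)$ lies on a strand for all large $n$.

For a word $w=w_0\dots w_{n-1}$ of signs put
\[
F_w=F_{w_{n-1}}\circ\dots\circ F_{w_0},\qquad U(w)=\|DF_w\|,\qquad
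S(w)=b^{n}/U(w).
\]
By (P1) and $|\det DF_w|=b^n$, the map $DF_w$ stretches unstable
vectors by $\asymp U(w)$, and its inverse stretches stable vectors by
$\asymp1/S(w)$. In both cases angles are multiplied by
$\asymp b^n/U(w)^2$. Also $U(w\tilde w)\asymp U(w)U(\tilde w)$, and the
same holds for $S$. If $P,Q\in\Lambda$ have a common itinerary at the
times $-n,\dots,k-1$, then
\begin{equation}\label{e:cell}
|P-Q|\le C\bigl((b/\lambda)^n+\lambda^{-k}\bigr).
\end{equation}
To see this, split $P-Q$ into a vector that is horizontal at time $-n$
and a vector that is vertical at time $k$.

For a left-infinite sequence $v=\dots v_{-2}v_{-1}$, the points that
stay bounded under $F_{v_{-1}}^{-1},F_{v_{-2}}^{-1},\dots$ form an
unstable line $L(v)$, which depends continuously on $v$. A point $P$
whose forward orbit avoids $\Gamma$ has a stable direction. Let
$\omega_P$ be the linear functional that vanishes on this direction and
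has $\omega_P(1,0)=1$.

\begin{lem}\label{angles}
Let $P,Q\in\Lambda$ be distinct. The constants below depend on
$\eta>0$.
\begin{enumerate}
\item[\rm(1)] Suppose that $P,Q$ lie on one stable line and their
preimages all stay $\eta$-far from $\Gamma$. Let $q$ be the longest
common suffix of their past itineraries $v,\tilde v$. Then
$|P-Q|\asymp S(q)$, and the angle between $L(v)$ and $L(\tilde v)$ is
$\asymp b^{-|q|}S(q)^2=S(q)/U(q)$.
\item[\rm(2)] Suppose that $P,Q$ lie on one unstable line and their
forward orbits stay $\eta$-far from $\Gamma$. Then
$\|\omega_P-\omega_Q\|\le C|P-Q|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) At time $-|q|$ the points are at distance $\asymp1$. The two
unstable directions then lie in $DF_+(K^u)$ and $DF_-(K^u)$, where the
slopes have opposite signs, so their angle is $\asymp1$. Apply $DF_q$.

(2) Let $w$ be the common beginning of the forward itineraries. Then
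$|P-Q|\asymp1/U(w)$, and both stable directions lie in
$DF_w^{-1}(K^s)$.
\end{proof}

\section{Subcontinua}\label{sec:cont}

The first lemma is the linear bound on local complexity for piecewise
affine homeomorphisms; compare~\cite{Bu}.

\begin{lem}\label{complexity}
For every $m\ge1$ there is $\delta>0$ with the following property. If
$E\subset\Theta$ and $\diam E\le\delta$, then $2m$ words of length $m$
suffice to provide an initial itinerary for every point of $E$. If
moreover $E$ is an unstable segment, it contains at most $2m$ points of
$\bigcup_{0\le j<m}F^{-j}(\Gamma)$.
\end{lem}

\begin{proof}
Each $F^{-j}(\Gamma)$ is a simple polygonal line with finitely many
edges, all stable. So every point is the center of a disk in which the
union of these $m$ lines consists of at most $2m$ stable radii. Take
$\delta$ smaller than a Lebesgue number of this cover of $\Theta$.
\end{proof}

The next lemma extends to continua an argument that~\cite{M} gives for
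segments.

\begin{lem}\label{cross}
For every $r>0$ there is $n(r)\ge1$ such that $F^{n(r)}(K)$ crosses $R$
whenever $K\subset F^{n(r)}(\Theta)$ is a continuum with
$\diam K\ge r$.
\end{lem}

\begin{proof}
Fix $m$ with $(2m)^{4/m}<\sqrt2$ and $(2m)^{1/m}\sqrt2<\lambda$, and
take $\delta$ from Lemma~\ref{complexity}. The diameter of a continuum
is at most the sum of the diameters of the sets in any finite cover of
it.

Let $K\subset\Lambda$ be a continuum with $\diam F^j(K)\le\delta$ for
all $j\ge0$. Cover it according to the itineraries at the times
$-n,\dots,4n-1$. By~\eqref{e:cell},
\[
\diam K\le C\,2^n(2m)^{4n/m}(2\sqrt2)^{-n}\to0,
\]
so $K$ is a point.

Now let $K\subset\Lambda$ be a nondegenerate continuum, and suppose
that no $F^j(K)$, $j\ge0$, meets both $\Gamma$ and $F(\Gamma)$. Given
$n$, iterate a very small subcontinuum until its diameter first exceeds
$\delta$. We get a continuum $K_1$ whose first $n$ preimages have
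diameters at most $\delta$. Its images do not meet $\Gamma$ at two
consecutive times. So $C(2m)^{n/m}2^{n/2}$ itineraries at the times
$-n,\dots,n-1$ suffice for $K_1$, and
$\delta\le C\bigl((2m)^{1/m}\sqrt2/\lambda\bigr)^n$. This is false for
large $n$. Hence some $F^j(K)$ meets both $\Gamma$ and $F(\Gamma)$, and
so it has points with $u<-\rho$ and points with $u>\rho$.

This property of $F^j(K)$ is open in the Hausdorff metric. If the lemma
failed, counterexamples $K_n\subset F^n(\Theta)$ would accumulate on a
nondegenerate continuum in $\Lambda$. As crossing persists under $F$,
this is a contradiction.
\end{proof}

\begin{rem}\label{incl}
Let $I\subset W$ be an arc and $\eps>0$. For all $i$ larger than a
number depending only on $I$ and $\eps$, the following holds. If $f$
maps a continuum $Z$ continuously into $\Theta$ and $f(Z)$ crosses $R$,
then $F^i(f(Z_1))$ is $\eps$-close to $I$ in the Hausdorff metric for
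some subcontinuum $Z_1$. Indeed, write $I=F^l(I_0)$ with
$I_0\subset A_X$, and choose $Z_1$ on which $(-\mu)^{i-l}u\circ f$ has
range $u(I_0)$.
\end{rem}

\begin{lem}\label{arcs}
The set $\HH$ is dense in $W$ in the line topology. Every arc
$K\subset\Lambda$ that meets $W$ is contained in some $F^n(A_X)$.
\end{lem}

\begin{proof}
The first statement follows from Lemma~\ref{cross}. If
$\diam F^{-n}(K)$ did not tend to $0$, then Lemma~\ref{cross} and
Remark~\ref{incl} would give $K\supset\Cl W=\Lambda$. But $\Lambda$ is
not an arc, since it contains infinitely many disjoint strands. So
$F^{-n}(K)\to X$. A set whose preimages all lie in $R$ is contained in
$A_X$.
\end{proof}

\section{Symbolic dynamics}\label{sec:symb}

Let $\alpha_n$ be the word consisting of one minus followed by $n$
pluses. Fix large integers $n_1\ne n_2$, and call $\alpha_{n_1}$ and
$\alpha_{n_2}$ \emph{letters}. Let $v$ be a left-infinite concatenation
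of letters, or a finite one preceded by infinitely many pluses. Let
$D(v)$ be the point $L(v)\cap\Gamma$.

The itinerary of $N$ has exactly one minus. The closure $\mathcal N$ of
the orbit of $N$ misses $\Gamma$, and the preimages of $D$ lie in the
open right half-plane and tend to $X$. Every bi-infinite sequence of
signs has a unique bounded orbit under the corresponding affine maps,
and this orbit depends continuously on the sequence (as in~\cite{I}).
Continue $v$ to the right by pluses. All shifts of the result are close
to itineraries of points of $\mathcal N$, so its bounded orbit stays
close to $\mathcal N$. The backward affine orbit of $D(v)$ approaches
this orbit exponentially, and $D(v)$ is close to $D$. This proves the
following.
\begin{enumerate}
\item[(P4)] For every small $\eps>0$ there are $j_0,n_0$ such that for
$n_1,n_2\ge n_0$ the point $D(v)$ has past itinerary $v$, and
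$F^{-j}(D(v))$ is $\eps$-close to $F^{-j}(D)$ for $0\le j\le j_0$ and
to $\mathcal N$ for $j>j_0$.
\end{enumerate}
So the preimages of $D(v)$ stay uniformly away from $\Gamma$. Hence
each $F^{-k}(D(v))$, $k\ge0$, is the center of an unstable segment of
fixed length whose points share its past itinerary. This segment lies
in $W$ if $v$ has finitely many minuses. In general it is a limit of
segments of $W$, and thus lies in $\Lambda$.

Fix a large integer $\ell$. A \emph{block of type} $i\in\{1,2\}$ is a
concatenation of $\ell$ letters, exactly $\ell-2$ of which are
$\alpha_{n_i}$. There are $\ell(\ell-1)/2$ blocks of each type. A
\emph{node} is a finite concatenation of blocks. The \emph{children} of
a node $w$ are the nodes $qw$, where $q$ is a block. A \emph{tree}
consists of a node, its root, and some descendants of the root, each
included together with its parent. A \emph{branch} of a tree is a
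left-infinite concatenation of blocks all of whose long suffixes made
of blocks belong to the tree.

Let $J_w\subset\Gamma$ be the convex hull of the points $D(vw)$, where
$v$ runs over left-infinite concatenations of blocks. The intervals of
two children of $w$ are disjoint: pulled back along the longest common
suffix, they lie on opposite sides of the $x$-axis. By
Lemma~\ref{angles} there is $\kappa\ge e^{-C\ell}$ with
$|J_{qw}|\ge\kappa|J_w|$ for all children. We may assume that $DF_\pm$
multiply $|x|$ on $K^u$ by at most $1/\kappa$. Let $m$ be the least
integer with $\lambda^m\kappa\ge1$. Since $m=O(\ell)$, we may also
assume that
\begin{equation}\label{e:many}
\ell(\ell-1)/2\ge24m+10.
\end{equation}
The \emph{width} of a segment is the length of its projection to the
$x$-axis. Fix a small $\delta>0$ such that Lemma~\ref{complexity}
applies to unstable segments of width at most $\delta$.

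We use a selection rule modelled on Schmidt's game~\cite{S}. Suppose
that a segment contains some disjoint subintervals and at most $2m$
marked points. To \emph{prune} means to keep a subinterval only if it
has a neighbor on each side and the convex hull of the three contains
no marked point. At most $6m+2$ subintervals are lost.

\begin{lem}\label{tree}
There are a tree $\T$, in which each node loses at most $6m+2$
children, and times $t(w)\ge1$ with $t(w)\le t(qw)\le t(w)+m$ for
children $qw\in\T$, such that:
\begin{enumerate}
\item[\rm(1)] $F^j(J_w)$ misses $\Gamma$ for $0<j<t(w)$, and
$F^{t(w)}(J_w)$ is an unstable segment with width in
$[\kappa\delta,\delta]$;
\item[\rm(2)] there is $\eta_1>0$ such that
$\dist(F^j(D(v)),\Gamma)\ge\eta_1$ for all branches $v$ and all
$j\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a root $w$ with $\kappa\delta\le|J_w|\le\delta$, and $t(w)=1$.
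Given $w\in\T$, mark the points of $F^{t(w)}(J_w)$ that lie in
$\bigcup_{0\le j<m}F^{-j}(\Gamma)$, and prune the images of the
intervals $J_{qw}$. These images have widths at least $\kappa^2\delta$.
For a kept child and $t(w)\le j<t(w)+m$, the neighbors therefore keep
$F^j(J_{qw})$ at distance at least $\kappa^2\delta$ from $\Gamma$. At
time $t(w)+m$ its width is at least $\kappa\delta$, so $t(qw)$ can be
chosen as required. Along a branch $t(w)\to\infty$. This gives (2) for
$j>0$, and (P4) gives it for $j<0$.
\end{proof}

For a branch $v$ put $\psi_v(P)=\omega_{F(D(v))}\bigl(F(P)-F(D(v))\bigr)$,
and let $\tilde y(P)$ be the signed vertical distance from $L(v)$ to
$P=(x,y)$. The formula for $F$ gives
\begin{equation}\label{e:psi}
\psi_v(P)=\tilde y(P)-\beta_\pm|x|,\qquad \beta_\pm\ge a-c-2d>0,
\end{equation}
where $\pm$ is the sign of $x$.

\section{Pairs of orbits}\label{sec:pairs}

We let $F$ act on both coordinates of $\Theta\times\Theta$, use the
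maximum metric, and denote the projections by $\pi_1,\pi_2$. A set of
pairs is \emph{$\eta$-thin} if $|P-Q|\le\eta$ for all its elements
$(P,Q)$. The results of this section play the role that
recognizability~\cite{Mo} plays for substitutions.

\begin{lem}\label{tips}
There is $\eta_0>0$ such that for every $\delta>0$ there are $\eta>0$
and $n_0$ with the following property. Let $n\ge n_0$ and let
$Z\subset\Theta\times\Theta$ be a continuum, one of whose projections
crosses $R$. If $F^j(Z)$ is $\eta_0$-thin for $0\le j\le n$ and
$F^n(Z)$ is $\eta$-thin, then $\dist(\pi_1Z,\pi_2Z)<\delta$.
\end{lem}

\begin{proof}
Fix a branch $v$ of $\T$, and write $P_j=F^j(D(v))$ and $\psi=\psi_v$.
Choose $\gamma$ much smaller than $\eta_1$, and then $\eta_0$ much
smaller than $\gamma$. The constants $C$ do not depend on these
choices. Suppose that $\pi_1Z$ crosses $R$ and
$\dist(\pi_1Z,\pi_2Z)\ge\delta$. We will lead a part of $Z$ through the
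fold at $P_0$ and find there a pair that separates.

\medskip\noindent{\bf Reaching the fold.}
Let $\Psi$ be the affine map equal to $F^k$ near $P_{-k}$. Let $S_k$ be
the length of a vertical vector whose preimage under $D\Psi$ has length
$\gamma$. The first $k$ preimages of the box
$B_k=\{|x|\le3\eta_0,\ |\tilde y|\le2S_k\}$ stay within $C\gamma$ of
those of $P_0$. So $F^{-k}=\Psi^{-1}$ on $B_k$, and for $P,Q\in B_k$
\begin{equation}\label{e:back}
|F^{-k}(P)-F^{-k}(Q)|\le\gamma|\tilde y(P)-\tilde y(Q)|/S_k
+C\lambda^{-k}.
\end{equation}

Let $I_k\subset\Psi^{-1}(L(v))$ be the segment of length $\gamma$
centered at $P_{-k}$. These segments are limits of segments of $W$, so
finitely many segments of $W$ approximate all of them to any given
accuracy. Take $\eps$ much smaller than $\gamma$. By Remark~\ref{incl}
there is $i$, independent of $k$ and $Z$, such that $F^i(Z)$ has a
subcontinuum whose first projection is $\eps$-close to $I_k$. On this
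projection $|\tilde y\circ\Psi|\le S_k$, and the range of $x\circ\Psi$
contains $[-2\eta_0,2\eta_0]$. Hence there is a continuum
$Z_*\subset F^{i+k}(Z)$ with
\[
x(\pi_1Z_*)=[-2\eta_0,2\eta_0],\qquad
\tilde y(\pi_1Z_*)\subset[-S_k,S_k].
\]

Put $U_j=\|DF^{j-1}(P_1)\|$. Let $k$ be the least positive integer with
$U_pS_k\le\gamma$, where $p=n-i-k$. For large $n$ it exists,
$U_pS_k\ge\gamma/C$, and both $k$ and $p$ tend to infinity with $n$.

\medskip\noindent{\bf Comparing the tips.}
As $Z_*$ is $\eta_0$-thin, both projections meet $\Gamma$, and
$|x|\le3\eta_0$ on them. By~\eqref{e:back}, for large $k$ the intervals
$\tilde y(\pi_1Z_*)$ and $\tilde y(\pi_2Z_*)$ are at distance at least
$\delta_1S_k$, where $\delta_1\in(0,1)$ does not depend on $k$ or $Z$.
Let $Q$ be a point of $\Gamma$ in the projection with the higher
interval, and let $P$ be a partner of $Q$ in $Z_*$. By~\eqref{e:psi},
$\psi(Q)=\tilde y(Q)$ and $\psi(P)\le\tilde y(P)$. Therefore
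\begin{equation}\label{e:gap}
\psi(P)\le S_k,\qquad\psi(Q)\ge-S_k,\qquad
\psi(Q)-\psi(P)\ge\delta_1S_k.
\end{equation}

Both points are within $C\eta_0$ of $P_0$. Put
$r=\max(|\psi(P)|,|\psi(Q)|)$. If $U_jr\le2\gamma$, their orbits stay
within $C\gamma$ of the orbit of $P_0$ up to time $j$. So they share
its itinerary at the times $1,\dots,j$, and
\begin{equation}\label{e:sep}
|F^j(P)-F^j(Q)|\ge U_j\bigl(\psi(Q)-\psi(P)\bigr)/C-C\eta_0\lambda^{-j}.
\end{equation}
If $r\le2S_k$, take $j=p$. The right-hand side is at least
$\delta_1\gamma/C-C\lambda^{-p}$, which exceeds $\eta$ when $\eta$ is
small and $n$ is large. If $r>2S_k$, then $\psi(Q)-\psi(P)\ge r/2$
by~\eqref{e:gap}. Take the largest $j\le p$ with $U_jr\le2\gamma$; it
exists since $r\le C\eta_0$. Then $U_jr\ge\gamma/C$, and the right-hand
side of~\eqref{e:sep} exceeds $\eta_0$. Both cases contradict the
assumptions.
\end{proof}

The lemma remains true if $\eta_0$ is decreased. So we may assume that
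$|P-Q|\le\eta_0$ implies $|u(P)-u(Q)|<\rho/2$. Now we remove the
assumption about the intermediate times.

\begin{prop}\label{sync}
For every $r>0$ there is $i_0\ge1$ such that for every $\delta>0$ there
are $\eta>0$ and $n_0$ with the following property. Let $n\ge n_0$ and
$i_0\le i\le n$. Let $Z\subset\Theta\times\Theta$ be a continuum such
that $\diam F^j(Z)\ge r$ for $i\le j\le n$ and $F^n(Z)$ is $\eta$-thin.
Then:
\begin{enumerate}
\item[\rm(1)] $F^j(Z)$ is $\eta_0$-thin for $i\le j\le n$;
\item[\rm(2)] if $i=i_0$, then $\dist(\pi_1Z,\pi_2Z)<\delta$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume $r\le\eta_0/4$. Put $i_0=n(r)$, and let $C_0$ be a
Lipschitz constant for $F^{-i_0}$ and $F^{-2i_0}$. Let $\eta$ and $n_*$
be given by Lemma~\ref{tips} for $\min(\delta,\eta_0/2)/C_0$, and put
$n_0=2i_0+n_*$. Decrease $\eta$ so that (1) holds for $j\ge n-i_0-n_*$
by uniform continuity.

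For smaller $j$ we use downward induction. Let $(P,Q)\in F^j(Z)$, and
take a subcontinuum $Z_1\subset F^j(Z)$ of diameter $r$ that contains
this pair. By Lemma~\ref{cross}, a projection of $F^{i_0}(Z_1)$ crosses
$R$. By the induction hypothesis, Lemma~\ref{tips} applies to
$F^{i_0}(Z_1)$. So $\dist(\pi_1Z_1,\pi_2Z_1)<\eta_0/2$, and
$|P-Q|\le\eta_0/2+2r\le\eta_0$. This proves (1). For (2), apply
Lemmas~\ref{cross} and~\ref{tips} in the same way to $F^{2i_0}(Z)$.
\end{proof}

\section{Embeddings}\label{sec:emb}

Let $e:\Lambda\to\R^2$ be an embedding. Extend it to a continuous map
$E:\R^2\to\R^2$, which need not be injective. Take a small open disk
$B$ around $e(X)$ with $e^{-1}(B)\subset\{|u|<\rho/2\}$, and a disk
$V\subset\{|u|<\rho/2\}$ around $X$ with $E(V)\subset B$.

For a strand $A$, the endpoints of $e(A)$ are outside $B$. We say that
two points of $B\smallsetminus e(A)$ are on the \emph{same side} of
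$e(A)$ if a path joining them in $B$ has intersection number $0$ modulo
$2$ with $e(A)$. This does not depend on the path.

\begin{lem}\label{sides}
Let $\Omega$ be the closed trapezoid between two strands, and let $A$
be a strand disjoint from $\Omega$. For all large $n$, the set
$e(\Lambda\cap\Omega^n\cap V)$ lies on one side of $e(A^n)$.
\end{lem}

\begin{proof}
Take two points of $\Lambda\cap\Omega^n\cap V$, and let
$I\subset\Omega$ be the preimage under $F^n$ of the segment joining
them. Then $|u|<\rho/2$ on $F^j(I)$ for $0\le j\le n$. Put
\[
\Phi=E\circ F^n,\qquad G=\Omega\cap\Phi^{-1}(\Phi(A)).
\]
Since $\Phi$ is injective on $\Lambda$, the set $\Phi(A)$ is an arc,
and $G$ is disjoint from $\Lambda$. For $Q\in G$ there is a unique
$\xi(Q)\in A$ with $\Phi(\xi(Q))=\Phi(Q)$, and $\xi$ is continuous. As
$F^n(\Theta)$ decreases to $\Lambda$, compactness gives
\begin{equation}\label{e:close}
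\sup_{Q\in G}|F^n(\xi(Q))-F^n(Q)|\to0\quad\text{as }n\to\infty.
\end{equation}

Let $G_0$ be the set of $Q\in G\cap I$ with $F^n(\xi(Q))\in A^n$. It is
closed and open in $G\cap I$, since $\Phi(I)\subset B$. Let $G_1$
consist of $(G\cap I)\smallsetminus G_0$ and of those $Q\in G$ with
$|u(Q)|=\rho$ or $|u(\xi(Q))|=\rho$. We claim that for large $n$,
independently of $I$, no component $Y$ of $G$ meets both $G_0$ and
$G_1$.

Let $Y$ meet $G_0$, and put $Z=\{(\xi(Q),Q):Q\in Y\}$. If both
projections of $F^j(Z)$ lie in $\{|u|<\rho\}$ for all $0\le j\le n$,
then $Y$ misses $G_1$. Otherwise let $i$ be the first time when this
fails. A pair coming from $G_0$ stays in $\{|u|<\rho/2\}$ up to time
$n$. By induction, for $i\le j\le n$ a projection of $F^j(Z)$ contains
a continuum in $R$ joining a point of that pair to $\{|u|=\rho\}$. So
$\diam F^j(Z)\ge r$, where $r>0$ depends only on $R$.

Apply Proposition~\ref{sync} with $\delta=\dist(A,\Omega)$; this is
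possible by~\eqref{e:close}. Part (2) shows that $i>i_0$. In particular
$|u(Q)|<\rho$ and $|u(\xi(Q))|<\rho$ on $Y$. If $Q\in Y\cap I$, then
part (1) gives $|u(F^j(\xi(Q)))|<\rho$ for $i\le j\le n$. The same
holds for $j<i$ by the choice of $i$. Thus $F^n(\xi(Q))\in A^n$, that
is, $Q\in G_0$. The claim follows.

Consequently $G$ has a closed and open subset $G_*$ that contains $G_0$
and misses $G_1$. The top and bottom of $\Omega$ lie in $\Lambda$, so
there is an open set $O\subset\Int\Omega$ with $O\cap G=G_*$. The set
$\Phi(O)$ misses the endpoints of $\Phi(A)$.

Consider the double cover of the plane branched at these two endpoints.
It is trivial over the complement of $\Phi(A)$, and the lift of a path
changes the sheet exactly when the path has odd intersection number
with $\Phi(A)$. Pull this cover back to $O$ by $\Phi$, and extend it
trivially over $\R^2\smallsetminus G_*$. We get a double cover of
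$\R^2$ with a section over $\R^2\smallsetminus G_*$. The cover is
trivial. Since $\Lambda$ is connected and misses $G_*$, the section
over $\Lambda$ lies in one component of the cover. The endpoints of $I$
are in $\Lambda$, so a lift of $I$ that starts on the section ends on
it. As $G_*\cap I=G_0$, this says that the path $\Phi|_I$ has even
intersection number with $e(A^n)$.
\end{proof}

From now on $F'$ is a second map of the family, primes denote the
objects associated with it, and $h:\Lambda\to\Lambda'$ is a
homeomorphism.

\begin{prop}\label{leaf}
The map $h$ takes $W$ onto $W'$, and it is a homeomorphism for the line
topologies.
\end{prop}

\begin{proof}
Apply Lemma~\ref{sides} to $e=h$, $A=A_X$, and the trapezoid $\Omega$
between $A_N^1$ and $A_N$. Near $X$ the sets $\Omega^n$ cover
$\Lambda\smallsetminus A_X$, and consecutive ones share a strand. So
all points of $\Lambda\smallsetminus A_X$ near $X$ are mapped to the
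same side of $h(A_X)$. By the Schoenflies theorem there is, on the
other side, a connected open set $O$ disjoint from $\Lambda'$ whose
boundary contains a subarc of $h(A_X)$. We may assume $X'\notin\Cl O$.

By (P3), $\partial F'^n(H')\subset W'\cup F'^n(\sigma')$. So for large
$n$ the set $O$ misses this boundary and is not contained in
$F'^n(H')$. Then $O$ is disjoint from $F'^n(H')$. Our subarc therefore
lies in $\partial F'^n(H')$, and hence in $W'$. Now Lemma~\ref{arcs},
applied to both maps, completes the proof.
\end{proof}

\section{Conjugacy}\label{sec:conj}

Replacing $h$ by $F'^{-k}\circ h\circ F^k$ with $k$ large, we may
assume that $h(X)$ is an interior point of $A_{X'}$ and $h^{-1}(X')$ is
an interior point of $A_X$. Then $h$ maps $[X,h^{-1}(X')]^u$ onto
$[h(X),X']^u$.

Choose $l$ such that $h^{-1}(A_{X'})$ lies in the interior of the arc
$F^l(A_X)$. Call a strand \emph{deep} if it has the form $A_0^l$, where
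the strand $A_0$ is sufficiently close to $A_X$. For a deep strand $A$,
let $\hat A$ be the component of $W'\cap\{|u'|<\rho'\}$, in the line
topology, that contains $h(A\cap\sigma)$. We ignore endpoints when
comparing such components with strands. As $A_0\to A_X$, the
parametrized arcs $F^l(A_0)$ converge uniformly to $F^l(A_X)$, and so
their images under $h$ converge uniformly as well. This has two
consequences.
\begin{enumerate}
\item[(D1)] The arc $\hat A$ joins the two lines $u'=\pm\rho'$, so it
meets $\HH'\cap\sigma'$. It tends to $A_{X'}$ as $A$ tends to $A_X$.
\item[(D2)] In fixed neighborhoods of $h(X)$ and $X'$, the arc $\hat A$
coincides with $h(A)$. In particular, if $\hat A$ is a deep strand,
then the same construction for $h^{-1}$ takes it back to $A$.
\end{enumerate}
A priori $\hat A$ may have many corners. Still, it divides the strip
$\{|u'|<\rho'\}$ into the parts above and below it. We take the disk
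$B$ so small that these parts are the two sides of $h(A)$ in $B$.

\begin{lem}\label{order}
If $V$ is small enough, the following holds. Let $A_1$ be a strand
below a strand $A\ne A_X$. For all large $n$, every point of
$\Lambda\cap V$ lying on or below $A_1^n$ is mapped by $h$ below
$\hat{A^n}$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{sides} to $A_1$ and the trapezoid between $A_X$ and
$A$. Since $h(X)$ is above $\hat{A_1^n}$, so is $\hat{A^n}$. Next apply
it to $A^1$ and the trapezoid between $A_1^1$ and $A_N$. We see that
the points of $\Lambda\cap V$ between $A_1^n$ and $A_N^{n-1}$ are
mapped to the side of $\hat{A^n}$ that contains $\hat{A_1^n}$, that is,
below.

Use these two facts for the pair $A_N^2$, $A_N^1$. There is $j_0$ such
that the arcs $\hat{A_N^j}$ move up as $j\ge j_0$ increases, and the
points between $A_N^{j+1}$ and $A_N^j$ are mapped below
$\hat{A_N^{j+2}}$. If $j_0\le j\le n-2$, they are thus mapped below
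$\hat{A_N^n}$, which is equal to or below $\hat{A^n}$. It remains to
shrink $V$ so that it lies above $A_N^{j_0}$.
\end{proof}

\begin{prop}\label{homoclinic}
There is a homeomorphism $g:W\to W'$ for the line topologies such that
$g\circ F=F'\circ g$, $g(X)=X'$, $g(N)=N'$, and $g$ maps $\HH_\sigma$
onto $\HH'_\sigma$ preserving the order along $\sigma$.
\end{prop}

\begin{proof}
The arcs $W_j=[F^j(N),F^{j+1}(N)]^u$ contain $X$, increase with $j$,
and exhaust $W$. For $P\in\HH_\sigma$ let $i(P)$ be the largest $i$
with $P\in F^i(\sigma)$, and let $j(P)$ be the least $j$ with
$P\in W_j$. The difference $j(P)-i(P)$ depends only on the orbit of
$P$. Since each $W_j\cap\sigma$ is finite, only finitely many orbits
have this difference below a given bound.

\medskip\noindent{\bf Strands go to strands.}
Fix $P\in\HH_\sigma$. For large $k$ let $A_k$ be the strand through
$F^k(P)$, and choose $Q_k\in\hat A_k\cap\HH'_\sigma$. Then $Q_k\to X'$.
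Consider the integers $j$ such that $i(Q_k)<j<j(Q_k)$ and $F'^j(N')$
lies on the same half of $W'$ as $Q_k$. The last condition only fixes
the parity of $j$.

For such $j$, the strand $A_{N'}^j$ lies above $\hat A_k$, and along
$W'$ it lies between $A_{X'}$ and $\hat A_k$. By (D1) and (D2) for
$h^{-1}$, there is a point $Q\in\HH_\sigma\cap V$ with
$h(Q)\in A_{N'}^j$. Then $Q\in[X,F^k(P)]^u$ by Proposition~\ref{leaf},
and $Q$ is above $A_{k-1}$ by Lemma~\ref{order}. So $F^{-k}(Q)$ belongs
to the finite set $[X,P]^u\cap F^{-1}(\sigma)$. Different $j$ give
different $Q$. Hence $j(Q_k)-i(Q_k)$ is bounded, and the points $Q_k$
lie on finitely many orbits. As they tend to $X'$, they lie on deep
strands for large $k$. So $\hat A_k$ is a deep strand, and $Q_k$ is
unique. We denote it by $\hat{F^k(P)}$.

Thus on any finite union of orbits the map $P\mapsto\hat P$ is defined
at all points of $\HH_\sigma$ close enough to $X$, and it sends them
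into a finite union of orbits. Near $X$ it is monotone along $W$ by
Proposition~\ref{leaf}, and it preserves the order along $\sigma$ by
Lemma~\ref{order}. The same is true for $h^{-1}$, and by (D2) the two
maps are inverse to each other.

\medskip\noindent{\bf The orbit of $N$.}
As usual, call $P\in\HH_\sigma$ \emph{primary} if no other point of
$\HH_\sigma$ lies between $X$ and $P$ both along $W$ and along
$\sigma$. This property depends only on the orbit. Its failure is
witnessed, all along the orbit, by a single orbit. So $P\mapsto\hat P$
and its inverse take primary points near the fixed points to primary
points.

Let us find the primary points. The arc $[X,N]^u$ meets $\sigma$ only
at its ends. The arc $[N,F^2(N)]^u$ has three edges. Its two corners
are $F^3(D)$, where $u<0$, and a point of $F(\Gamma)$, where $u>0$. So
its interior meets $\sigma$ at one point $N_*$. This point is below the
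$x$-axis, and hence between $N$ and $F(N)$ on $\sigma$. Every orbit in
$\HH\smallsetminus\{X\}$ has a point in $[N,F^2(N))^u$, and if that
point is not in $\sigma$, then the orbit of $N$ shows that the orbit is
not primary. Therefore the primary points, listed from the bottom of
$\sigma$, are
\[
N,\ N_*,\ F(N),\ F(N_*),\ F^2(N),\ \dots
\]
They lie on the two halves of $W$ in the pattern right, right, left,
left, and so on. The same description holds for $F'$. Hence there is
$k_0$ such that $\hat{F^k(N)}=F'^{k+k_0}(N')$ for all large $k$.

\medskip\noindent{\bf The limit.}
Let $\HH_j$ be the finite set of points $P\in\HH\cap W_j$ with $P\ne X$
and $F^j(P)\in\sigma$. Then
$F^k(\HH_j)=\HH_\sigma\cap W_{k+j}\cap F^{k-j}(\sigma)$ for $k\ge j$.
This set is described by the two orders and the orbit of $N$. So for
large $k$ the formula
\[
g_k(P)=F'^{-k-k_0}\bigl(\hat{F^k(P)}\bigr)
\]
defines a bijection $\HH_j\to\HH'_j$. It is monotone along $W$ and
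takes the endpoint $F^j(N)$ to $F'^j(N')$. There is only one such
bijection, so $g_k(P)$ is eventually constant. Call its value $g(P)$,
and put $g(X)=X'$. From $g_{k+1}=F'^{-1}\circ g_k\circ F$ we get
$g\circ F=F'\circ g$. The statements about $N$ and $\sigma$ hold for
$g_k$, and so for $g$. By Lemma~\ref{arcs}, the monotone bijection
$g:\HH\to\HH'$ extends to $W$.
\end{proof}

\begin{prop}\label{conj}
A map $g$ as in Proposition~\ref{homoclinic} extends to a homeomorphism
$g:\Lambda\to\Lambda'$ with $g\circ F=F'\circ g$.
\end{prop}

\begin{proof}
By symmetry it is enough to prove that $g$ is uniformly continuous in
the metric of the plane. Suppose that $P_i,Q_i\in W$, $|P_i-Q_i|\to0$
and $|g(P_i)-g(Q_i)|\ge r>0$. By Lemma~\ref{cross} and
Remark~\ref{incl} there is $k$ with the following property: if
$K\subset F'^k(\Theta')$ is a continuum and $\diam K\ge r$, then
$F'^k(K)$ contains continua very close to $A_{X'}$ and to $A_{N'}$.

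We may assume that $F^k(P_i)$ and $F^k(Q_i)$ converge to a point $P$.
Fix $n>2k$, with $P\notin F^n(\sigma)$ if $P\ne X$. By (P3), $F^n(H)$
contains $\Lambda$ and is a finite union of polygons $F^j(H_1)$,
$j\ge n$. So $F^k(P_i)$ and $F^k(Q_i)$ can be joined in $F^n(H)$ by
paths $\gamma_i$ that shrink to $P$.

Fix a large $i$. Take an arc $W_l$ that contains the endpoints of
$\gamma_i$ and the unstable sides of these polygons. It touches the
line $\{u=0\}$ without crossing at finitely many corners, all in
$\Int\Theta$. Push the line slightly off these corners, and do the same
for $W'_l$ and $\{u'=0\}$. Now $W_l$ consists of arcs that end on the
line and lie alternately on its two sides. The map $g$ takes them to
the corresponding arcs of $W'_l$, preserving the sides and the order of
the endpoints on the line. By the Schoenflies theorem, applied region
by region, $g|_{W_l}$ extends to a homeomorphism $\varphi$ of the plane
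that takes one perturbed line onto the other.

The polygon $F^j(H_1)$ is bounded by $[X,F^j(N)]^u$ and $F^j(\sigma)$.
After a small enough perturbation the resulting Jordan domains still
cover $\gamma_i$. Indeed, either $\gamma_i$ is away from $F^n(\sigma)$,
or it is near $X$, where the domains with $j=n$ and $j=n+1$ together
cover $\Theta$. Their images under $\varphi$ are the corresponding
domains for $F'$. The boundaries of the latter lie in the disk
$F'^{n-1}(\Theta')$, because $F'^n(\sigma')\smallsetminus\{X'\}$ lies
in its interior. Hence $\varphi(\gamma_i)\subset F'^{n-1}(\Theta')$.

The continuum $K=F'^{-k}(\varphi(\gamma_i))$ lies in $F'^k(\Theta')$
and contains $g(P_i)$ and $g(Q_i)$. By the choice of $k$, the path
$\varphi(\gamma_i)$ meets the perturbed line both between $X'$ and
$F'^2(N')$ and between $F'(N')$ and $N'$. So $\gamma_i$ meets the
perturbed line between $X$ and $F^2(N)$ and between $F(N)$ and $N$.
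This is impossible, since $\diam\gamma_i\to0$.
\end{proof}

\section{Parameters}\label{sec:par}

Let $g$ be the conjugacy of Proposition~\ref{conj}. We return to the
setting of Section~\ref{sec:symb}. We do not know that $g$ preserves
itineraries. However, it preserves them on $\mathcal N$. So, by (P4),
if $n_1,n_2$ are large, there is $j_1$ such that at the times
$j\le-j_1$ the orbit of $g(D(v))$ has itinerary $v$ and stays uniformly
away from $\Gamma$.

\begin{lem}\label{tree2}
There are a tree $\T_1\subset\T$, in which each node has all but at
most $12m+4$ of its children, and an integer $j_*$ with the following
property. For the branches $v$ of $\T_1$, the orbits of the points
$g(D(v))$ lie on $\Gamma$ at time $j_*$ and stay uniformly away from
$\Gamma$ at all other times. After increasing $j_1$, we have
$|j_*|<j_1$, and their itineraries at the other times $|j|<j_1$ do not
depend on $v$.
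\end{lem}

\begin{proof}
We first control the future. The idea is to prune again, on an arc of
$W'$.

Take a very long node $w_1\in\T$. Truncating a sequence that ends with
the upper neighbor of $w_1$, we get $v_*$ with finitely many minuses
such that $D(v_*)$ is above $J_{w_1}$ and very close to it. Let
$I\subset W$ be a segment of $L(v_*)$, of fixed length, that goes to
the right from $D(v_*)$. By~\eqref{e:psi}, for each branch $v$ through
$w_1$ there is a point $D^*(v)\in I$, very close to $D(v)$, at which
$\psi_v=0$. The segment from $F(D^*(v))$ to $F(D(v))$ has the stable
direction of $F(D(v))$, and its images shrink exponentially. These
segments are pairwise disjoint, so the points $D^*(v)$ are ordered as
the points $D(v)$ are.

For a descendant $w\in\T$ of $w_1$, let $I_w$ be the convex hull of the
points $D^*(v)$ over the branches through $w$. The intervals of the
children of $w$ are disjoint. By Lemma~\ref{tree}, $F^{t(w)}$ is affine
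on $I_w$, and the image has length $\asymp1$.

The arc $g(I)\subset W'$ has finitely many corners. So there is a node
$w_2$ such that $g(I_{w_2})$ is a segment and $t_0=t(w_2)$ is as large
as we wish. For the descendants $w$ of $w_2$ consider the arcs
$g(F^{t(w)-t_0}(I_w))$. If $t_0$ is large, they are so small that
Lemma~\ref{complexity} for $F'$ and $m$ applies to them. Their subarcs
corresponding to the children have diameters bounded below, since
$g^{-1}$ is uniformly continuous. If the arc of $w$ is a segment, mark
on it the points of $\bigcup_{0\le j<m}F'^{-j}(\Gamma)$ and prune the
children of $w$ in $\T$. The arcs of the kept children are again
segments. We obtain a tree with root $w_2$. As in Lemma~\ref{tree}, for
its branches the forward orbits of $g(D^*(v))$ stay uniformly away from
$\Gamma$. After increasing $j_1$, the same is true for $g(D(v))$ at the
times $j\ge j_1$.

Next we show that the orbit of $g(D(v))$ meets $\Gamma$. Otherwise it
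stays a positive distance from $\Gamma$ at all times. Fix a small
$\gamma>0$. For large $n$ take points $P^\pm\in L(v)$, on the two sides
of $\Gamma$, with
\[
\psi_v(P^+)=\psi_v(P^-)=-\gamma/\|DF^{n-1}(F(D(v)))\|.
\]
The segment $[P^-,P^+]$ lies in $\Lambda$, and at all times $j\le n$ it
stays within $C\gamma$ of the orbit of $D(v)$. So the points of the arc
$g(F^n([P^-,P^+]))$ share one past itinerary. This arc therefore lies
in a line, and $g(F^n(D(v)))$ is between its endpoints. But
$|F^n(P^+)-F^n(P^-)|\to0$, while
$|F^n(P^\pm)-F^n(D(v))|\ge\gamma/C$. This contradicts the uniform
continuity of $g$ and $g^{-1}$.

So each of our orbits meets $\Gamma$ at some time $|j|<j_1$. Only
finitely many points do so twice, since $\Gamma\cap F'^k(\Gamma)$ is
finite for $k\ge1$. Choose a branch for which there is only one such
time $j_*$. By continuity, the subtree rooted at a sufficiently long
node of this branch has the required properties.
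\end{proof}

Let $\nu_n$ be the modulus of the contracting eigenvalue of
$DF_{\alpha_n}$, and define $\nu'_n$ in the same way.

\begin{prop}\label{ratio}
The ratio $\theta_n=\log\nu'_n/\log\nu_n$ is the same for all large
$n$.
\end{prop}

\begin{proof}
Suppose not, and choose large $n_1,n_2$ with
$\theta_{n_1}\ne\theta_{n_2}$. We have
$S(\alpha_{n_i}^k)\asymp\nu_{n_i}^k$ uniformly in $k$. So every
concatenation $q$ of blocks of type $i$ satisfies
$\log S'(q)/\log S(q)=\theta_{n_i}+O(1/\ell)$. Fix $\ell$ so large that
\begin{equation}\label{e:types}
\left|\frac{\log S'(q_1)}{\log S(q_1)}-
\frac{\log S'(q_2)}{\log S(q_2)}\right|\ge
\frac{|\theta_{n_1}-\theta_{n_2}|}2
\end{equation}
whenever $q_i$ consists of blocks of type $i$. Take the tree $\T_1$.
Constants may now depend on these choices, but not on the nodes.

\medskip\noindent{\bf Magnified sets of tips.}
Put $T(w)=t(w)-t_1$, with a constant $t_1$. If $t_1$ is large, then for
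every long node $w\in\T_1$ the points $g(D(vw))$, where $vw$ is a
branch, have a common itinerary from time $-|w|$ to time $T(w)$. Put
$Y_w(v)=F^{T(w)}(D(vw))$. By Lemmas~\ref{tree} and~\ref{tree2},
\begin{equation}\label{e:config}
Y_w(v)=G_w(L(v)\cap\Gamma_w),\qquad
g(Y_w(v))=G'_w(L'(v)\cap\Gamma'_w).
\end{equation}
Here $\Gamma_w=F_w^{-1}(\Gamma)$, and $\Gamma'_w$ is the preimage of
$\Gamma$ under an affine branch of $F'^{|w|+j_*}$. Both lines are
stable. The maps $G_w$ and $G'_w$ are affine branches of the iterates
of order $|w|+T(w)$, restricted to these lines. Their images are
unstable lines.

The stretching factors of $G_w$ and $G'_w$ are $\asymp1$. To see this,
take branches through two children of $w$ that are not neighbors. The
corresponding points $Y_w(v)$ are at distance $\asymp1$ by
Lemma~\ref{tree}. So are their images under $g$, and by
Lemma~\ref{angles} so are the points on $\Gamma_w$ and on $\Gamma'_w$.
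Now let a suffix $q$ of $v$ consist of blocks, and put $j=T(qw)-T(w)$.
Comparing the factors for $w$ and $qw$, we get
\begin{equation}\label{e:scale}
\|DF^j(Y_w(v))\|\asymp1/S(q),\qquad
\|DF'^j(g(Y_w(v)))\|\asymp1/S'(q).
\end{equation}

Regard the right-hand sides of~\eqref{e:config} as functions of an
unstable line that meets $\Theta$, respectively $\Theta'$. They form
precompact families in the $C^1$ topology. So for every $\eps>0$ there
are long nodes $w\ne\tilde w$ of $\T_1$ for which both pairs of
functions are $\eps$-close. Call $v$ \emph{good} if $vw$ and
$v\tilde w$ are both branches of $\T_1$. By~\eqref{e:many}, when a good
sequence is built from right to left, at least two blocks of each type
are available at each step. For good $v$ put
\begin{align*}
\Delta(v)&=\omega_{Y_w(v)}\bigl(Y_{\tilde w}(v)-Y_w(v)\bigr),\\
\Delta'(v)&=\omega'_{g(Y_w(v))}\bigl(g(Y_{\tilde w}(v))-g(Y_w(v))\bigr).
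\end{align*}
Both are $O(\eps)$. If good sequences $v,\tilde v$ have a common suffix
$q$, then Lemma~\ref{angles} and the $C^1$ closeness give
\begin{equation}\label{e:lip}
|\Delta(v)-\Delta(\tilde v)|\le C\eps S(q),\qquad
|\Delta'(v)-\Delta'(\tilde v)|\le C\eps S'(q).
\end{equation}

For small $\eps$, and a suffix $q$ of $v$ that consists of blocks, we
also have
\begin{equation}\label{e:transfer}
|\Delta(v)|\asymp S(q)\ \Longrightarrow\ |\Delta'(v)|\asymp S'(q),
\end{equation}
with constants independent of $\eps$. Indeed, as long as the orbits of
$Y_w(v)$ and $Y_{\tilde w}(v)$ stay close, their distance at time $i$
is $\asymp\|DF^i(Y_w(v))\|\,|\Delta(v)|$, up to an error $O(\eps)$. The
same holds for their images under $g$, with primes. By~\eqref{e:scale},
there is a time $i=j-O(1)$ up to which the first distance is smaller
than a fixed small number, and at which it is $\asymp1$. By uniform
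continuity this is also true for the images. So
$\|DF'^j(g(Y_w(v)))\|\,|\Delta'(v)|\asymp1$, and~\eqref{e:transfer}
follows from~\eqref{e:scale}.

\medskip\noindent{\bf The function $\Delta$ is not identically zero.}
The lines $\Gamma_w$ and $\Gamma_{\tilde w}$ are not parallel. In fact,
$DF_\pm^{-1}$ acts on the ratio $z=x/y$ of a stable vector by
$z\mapsto1/(bz+c\pm a)$. This map is injective, and its values are
nonzero with sign $\pm$. So the direction of $\Gamma_w$ determines $w$.

Suppose that $\Delta\equiv0$. Let good sequences $\tilde v\ne v$ tend
to $v$, and consider the ratio
\[
|Y_{\tilde w}(\tilde v)-Y_{\tilde w}(v)|\,/\,|Y_w(\tilde v)-Y_w(v)|.
\]
By Lemma~\ref{angles}(1), the angle between $L(v)$ and $L(\tilde v)$ is
negligible compared with these distances. So the ratio tends to a
constant multiple of $|e\wedge f_w|/|e\wedge f_{\tilde w}|$, where
$e,f_w,f_{\tilde w}$ are unit vectors along
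$L(v),\Gamma_w,\Gamma_{\tilde w}$. This is a nonconstant M\"obius
function of the slope of $L(v)$, and it is bi-Lipschitz on unstable
slopes.

On the other hand, $\Delta\equiv0$ means that $Y_{\tilde w}(v)$ is the
projection of $Y_w(v)$, along its stable direction, from one fixed
unstable line to another. By Lemma~\ref{angles}(2), the same argument
shows that the limit is a Lipschitz function of $\omega_{Y_w(v)}$.
Compare the two expressions at two good sequences with longest common
suffix $q$. Lemma~\ref{angles} gives $b^{-|q|}S(q)^2\le C_1S(q)^2$,
where $C_1$ may depend on $w$ and $\tilde w$ but not on $q$. This is
false for long $q$.

\medskip\noindent{\bf Comparing the two types.}
Fix a large integer $k$, and take $\eps$ small in terms of $k$. Choose
a good $v_0$ with $\Delta(v_0)\ne0$, and a suffix $q_0$ of $v_0$,
consisting of blocks, with $S(q_0)\asymp|\Delta(v_0)|$. It has more
than $k$ blocks, and $S'(q_0)\asymp|\Delta'(v_0)|$
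by~\eqref{e:transfer}. Remove its $k$ leftmost blocks and call the
result $q$. Then $S(q)\le C^kS(q_0)$ and $S'(q)\le C^kS'(q_0)$. So,
by~\eqref{e:lip}, all good $v$ ending with $q$ satisfy
\[
|\Delta(v)|\asymp S(q_0),\qquad|\Delta'(v)|\asymp S'(q_0),
\]
with constants independent of $k$.

For $i=1,2$ take such a $v$ in which all blocks to the left of $q$ have
type $i$. It has a suffix $q_iq$, consisting of blocks, with
$S(q_iq)\asymp S(q_0)$. By~\eqref{e:transfer},
$S'(q_iq)\asymp S'(q_0)$. Therefore $S(q_1)\asymp S(q_2)$ and
$S'(q_1)\asymp S'(q_2)$, while $S(q_1)\to0$ as $k\to\infty$. This
contradicts~\eqref{e:types}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If the attractors are homeomorphic, Propositions~\ref{homoclinic},
\ref{conj} and~\ref{ratio} give $\theta>0$ such that
$\log\nu'_n=\theta\log\nu_n$ for all large $n$. We show in the Appendix
that this forces $(a,b,c)=(a',b',c')$.
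\end{proof}

\begin{rem}
A conjugacy between attractors is in particular a homeomorphism. So,
within (A1)--(A3), no map $F_{a,b,c}$ with $c>0$ is conjugate on its
attractor to a Lozi map. Thus the three-parameter family is essentially
larger than the Lozi family, as the computations in~\cite{MS2}
suggested.
\end{rem}

\appendix
\section*{Appendix: eigenvalues}

We have $\mu-\nu=a+c$ and $\mu\nu=b$. Put
\[
\tau=\frac\nu\mu\in(0,1),\qquad\xi=\frac{2a}{\mu+\nu}-1.
\]
Then $\xi>0$, because $2a-\mu-\nu=a-c-2\nu$ and $\nu<b<1/2$. The
numbers $\nu,\tau,\xi$ determine $a,b,c$.

The matrix $DF_{\alpha_n}=(DF_+)^nDF_-$ has determinant $(-b)^{n+1}$
and trace
\[
\mu\xi(-\mu)^n+\nu(2+\xi)\nu^n.
\]
It suffices to check the trace for $n=0$ and $n=1$, where it equals
$a-c$ and $c^2-a^2+2b$. Write the expanding eigenvalue as
$\mu\xi(-\mu)^nf$, and put $z=(-\tau)^n$. Then $f$ is the root near $1$
of
\[
f^2-\Bigl(1+\frac{\tau(2+\xi)}{\xi}z\Bigr)f-\frac{\tau}{\xi^2}z=0.
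\]
Expanding in $z$, we obtain
\[
-\log\nu_n=-(n+1)\log\nu+\log\xi+\beta z-\beta\zeta z^2+O(z^3),
\]
where
\[
\beta=\frac{\tau(1+\xi)^2}{\xi^2},\qquad
\zeta=\frac{\tau\bigl(2+(1+\xi)^2\bigr)}{2\xi^2}.
\]

Suppose that $\log\nu'_n=\theta\log\nu_n$ for all large $n$. The linear
and constant terms must agree, and in particular
$\log\nu'=\theta\log\nu$. The first exponentially small terms give
$\tau'=\tau$ and $\beta'=\theta\beta$. The next ones give
$\zeta'=\zeta$. For fixed $\tau$, the number $\zeta$ is strictly
decreasing in $\xi>0$. So $\xi'=\xi$, and hence $\beta'=\beta$,
$\theta=1$ and $\nu'=\nu$. Therefore $(a',b',c')=(a,b,c)$.

\end{document}
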